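# Poisson traces on affine Grassmannian slices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the graded zeroth Poisson homology of every affine Grassmannian slice of type ADE. It equals the intersection cohomology of the dual Nakajima quiver variety, as conjectured by Proudfoot and Nakajima. We also prove the Etingof–Schedler conjecture for every affine Grassmannian slice, of any type, that admits a symplectic resolution. Both proofs start from the dressing action, which turns Poisson traces into invariant vectors at the critical level.

## 1. Introduction

For an affine Poisson variety $X$, put $HP_0(X)=\mathcal O(X)/\{\mathcal O(X),\mathcal O(X)\}$. Its dual is the space of Poisson traces. Etingof and Schedler [ES1] refined this space to a right D-module $M(X)$. For an embedding of $X$ in an affine space $A$, it is the quotient of $D_A$ by the right ideal generated by the equations of $X$ and lifts of the Hamiltonian vector fields. Two conjectures describe these invariants.

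* **Etingof–Schedler** [ES2, Conj. 6.1]. If $\pi:\widetilde X\to X$ is a symplectic resolution, then $M(X)\cong\pi_*\omega_{\widetilde X}$. In particular, $HP_0(X)\cong H^{\dim X}(\widetilde X)$.
* **Proudfoot** [P, Conj. 3.4], in its non-equivariant form. If $X$ and $X^!$ are symplectic dual cones, then $HP_0(X)\cong IH^*(X^!)$ as graded spaces. Nakajima [N2, §4] formulated this for Coulomb and Higgs branches.

**Previous results.** The first conjecture is known for nilpotent cones and their Slodowy slices, for symmetric powers of symplectic surfaces and Kleinian singularities, and for hypertoric varieties; see [ES2, P, PS]. It fails for certain quivers with loops [T, Rem. 2.15].

The second is known for hypertoric varieties and for the pairs formed by Kleinian singularities and minimal orbits [P]. Bellamy and Schedler [BS, Cor. 3.1] proved it for Slodowy slices in the full nilpotent cone of $\mathfrak{sl}_N$. In the notation below, this is type A with $\lambda=N\omega_1$.

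Affine Grassmannian slices are among the basic examples listed in [PS]. To my knowledge both conjectures were open for them, even in type A. The recent proof of the quantum Hikita conjecture for minuscule framings [DKK] concerns a related invariant, the formally twisted traces on quantizations.

**New results.** Let $\mathfrak g$ be a simple complex Lie algebra and let $\mu\le\lambda$ be dominant coweights. Let $W^\lambda_\mu$ be the transversal slice to the orbit of $t^\mu$ in the Schubert variety $X_\lambda$ of the affine Grassmannian. Loop rotation grades $\mathcal O(W^\lambda_\mu)$, and the Poisson bracket has degree $-1$.

For simply-laced $\mathfrak g$, identify weights with coweights. Let $\Delta(\lambda)=\bigoplus_k\Delta(\lambda)_k$ be the graded local Weyl module of $\mathfrak g[t]$, and $V_\mu$ the simple $\mathfrak g$-module. Let $\mathfrak M_0(\lambda,\mu)$ be the affine quiver variety with framing $\lambda$ and dimension vector $\lambda-\mu$. Put $n_{\lambda\mu}=\frac12\big((\lambda,\lambda)-(\mu,\mu)\big)$.

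**Theorem A.** *If $\mathfrak g$ is simply laced, then for all dominant $\mu\le\lambda$ and all $d$,*
$$\dim HP_0(W^\lambda_\mu)_d=[\Delta(\lambda)_{n_{\lambda\mu}-d}:V_\mu]=\dim IH^{2d}(\mathfrak M_0(\lambda,\mu)).$$

No symplectic resolution is assumed. By [BFN], this proves Nakajima's prediction $HP_0(\mathcal M_C)\cong IH^*(\mathcal M_H)$ for all ADE quiver gauge theories with dominant $\mu$.

**Theorem B.** *Let $\mathfrak g$ be of any type. For every projective symplectic resolution $\pi:\widetilde W\to W^\lambda_\mu$, we have $M(W^\lambda_\mu)\cong\pi_*\omega_{\widetilde W}$.*

In type A the slices are the intersections of nilpotent orbit closures with Slodowy slices, by the Mirković–Vybornov isomorphism; see [WWY]. So both conjectures hold for all such intersections. For partitions $\mu\le\lambda$, the Hilbert series of $HP_0$ is $q^{n_{\lambda\mu}}K_{\mu^t\lambda^t}(q^{-1})$, where $K$ is the Kostka polynomial. This makes the formula of [PS, Prop. 7.1] unconditional.

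We do not treat the reverse prediction $HP_0(\mathcal M_H)\cong IH^*(\mathcal M_C)$ in types D and E. In non-simply-laced types, we obtain only an upper bound on the graded pieces (Proposition 4.3).

**Method.** Zeng [Ze, §§3.3, 6.1] identifies the cotangent Lie algebroid of $G_1[[t^{-1}]]$ with the algebroid of the dressing action of $\mathfrak g[t]$. It follows there that the twisted zeroth homology of this algebroid is dual to the centre of an affine vertex algebra.

We carry this idea to all slices in §3. The twist that yields Poisson traces is the critical one. In §4 we lower the level by one, which lets a level-one Demazure module detect the support of a trace. That step is inspired by the coset construction of W-algebras [ACL]. For Theorem B we combine §3 with a characteristic cycle estimate.

## 2. Notation and quoted results

Let $G$ be the simply connected group of $\mathfrak g$, with maximal torus $T$, rank $r$ and dual Coxeter number $h$. Normalize the invariant form so that long roots have square length $2$, and let $\iota:\mathfrak t\to\mathfrak t^*$ be the induced map.

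Let $\mathrm{Gr}$ be the affine Grassmannian of the adjoint group. Put $K=G[[t]]$, $\mathfrak k=\mathfrak g[[t]]$, $O_\lambda=Kt^\lambda$ and $X_\lambda=\overline{O_\lambda}$. We write $\check V_\nu$ for simple modules of the Langlands dual algebra $\check{\mathfrak g}$, and $V[\mu]$ for a weight space.

**Schubert varieties** [Ku; Zh, §1]. The ind-scheme $\mathrm{Gr}$ is the union of the varieties $X_\lambda$. Each is normal, and $X_\lambda\setminus O_\lambda$ has codimension at least two.

Fix a component of $\mathrm{Gr}$, and let $\mathcal L$ be its level-one line bundle. The fibre of $\mathcal L$ at $t^\lambda$ has weight $\iota\lambda$. The Demazure modules $D_\lambda=\Gamma(X_\lambda,\mathcal L)^*$ form an increasing family, whose union is a level-one integrable module $L$.

For $\lambda\le\lambda'$, the subscheme $X_\lambda\subset X_{\lambda'}$ is cut out by sections of $\mathcal L$. This is the Kac–Moody form of a theorem of Ramanathan. It follows from [Li]: the ideal is spanned by the standard monomials vanishing on $X_\lambda$, and each of these has a vanishing factor.

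The determinant of $T_{t^\lambda}O_\lambda$ has weight $\sum_{\alpha>0}\langle\alpha,\lambda\rangle\alpha=h\,\iota\lambda$. A character of the stabilizer $K_\lambda$ is determined by its restriction to $T$. Hence, equivariantly,
$$\omega_{O_\lambda}\cong\mathcal L^{-h}|_{O_\lambda}.\tag{2.1}$$

**Slices** [KWWY, §2]. In the thick Grassmannian put $W_\mu=G_1[[t^{-1}]]t^\mu$, where $G_1[[t^{-1}]]$ is the first congruence subgroup. Then $W^\lambda_\mu=W_\mu\cap X_\lambda$. Letting $\alpha$ run over the roots and $0$, define
$$\mathfrak u=\!\!\bigoplus_{0\le j<\langle\alpha,\mu\rangle}\!\!\mathfrak g_\alpha t^j,\qquad
\mathfrak s=\!\!\prod_{j\ge\max(0,\langle\alpha,\mu\rangle)}\!\!\mathfrak g_\alpha t^j,\qquad
\mathfrak j=\!\!\bigoplus_{j<\min(0,\langle\alpha,\mu\rangle)}\!\!\mathfrak g_\alpha t^j .$$
Then $\mathfrak k=\mathfrak u\oplus\mathfrak s$ and $\mathfrak s=\operatorname{Lie}K_\mu$. The residue pairing puts $\mathfrak s$ and $\mathfrak j$ in duality.

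The pro-unipotent group obtained by completing $\mathfrak j$ acts simply transitively on $W_\mu$. With $U=\exp\mathfrak u$, the action map embeds $U\times W_\mu$ as an open subset of the thick Grassmannian. It embeds $U\times W^\lambda_\mu$ as an open subset of $X_\lambda$. We call these open sets *the chart*.

Up to a nonzero scalar, the Poisson bracket is
$$\{f,f'\}=\sum_b z^b(f)\,y_b(f'),\tag{2.2}$$
where $y_b$ and $z^b$ are dual bases of $\mathfrak g[t]$ and $t^{-1}\mathfrak g[t^{-1}]$. The slice $W^\lambda_\mu$ is a cone with vertex $t^\mu$. Its symplectic leaves are its intersections with the orbits $O_\nu$.

**D-modules** [BD, §7.11; FG]. We use right D-modules. For such a module $\mathcal F$, let $\mathcal F_X$ be the subsheaf killed by the ideal of $X$. Derivations of $\mathcal O_X$ act on $\mathcal F_X$.

Coherent $K$-equivariant D-modules on $\mathrm{Gr}$ form a semisimple category. Its simple objects are the intersection cohomology modules $\mathcal I_\mu$ [MV]. By semisimplicity, $\mathcal I_\mu$ is the underived direct image of $\omega_{O_\mu}$.

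The space $\Gamma(\mathrm{Gr},\mathcal I_\mu\otimes\mathcal L^m)$ is a smooth $K$-integrable $\widehat{\mathfrak g}$-module of level $-m$. Let $\mathbb V$ be the vacuum module at the critical level $-h$, and put $\mathfrak z=\mathbb V^K$.

**Theorem 2.1** (Feigin–Frenkel, Beilinson–Drinfeld; [BD, §§5.4–5.6], see also [FG, §1] and [R, §1]). *The algebra $\mathfrak z$ is the algebra of functions on $\check{\mathfrak g}$-opers on the disc, and*
$$\Gamma(\mathrm{Gr},\mathcal I_\mu\otimes\mathcal L^h)\cong\mathbb V\otimes_{\mathfrak z}\mathcal V_\mu .$$
*Here $\mathcal V_\mu$ is the vector bundle associated with $\check V_\mu$ and the fibre of the universal oper at the origin. These identifications are compatible with loop rotation.*

In particular, $\mathfrak z$ is a polynomial algebra with one generator in each degree $n>e_i$, for each exponent $e_i$ of $\mathfrak g$. Up to a shift of grading, $\mathcal V_\mu\cong\mathfrak z\otimes\check V_\mu$, with the principal grading on $\check V_\mu$.

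## 3. Dressing and Hamiltonian flow

Write $W=W^\lambda_\mu$ and $\xi_f=\{f,-\}$.

**Lemma 3.1.** *On the chart $U\times W$, the $\mathcal O$-module of derivations generated by $\mathfrak k$ equals the one generated by $\mathfrak u$ and the fields $\xi_f$ on the second factor.*

*Proof.* For $y\in\mathfrak g[t]$, define a derivation $\bar y$ of $\mathcal O(W_\mu)$ as follows: extend a function $U$-invariantly, apply $y$, and restrict to $W_\mu$. For $\mu=0$ this is the dressing action. The derivation $\bar y$ preserves the ideal of $W$, and it vanishes for $y\in\mathfrak u$.

Choose the $y_b$ in (2.2) from the spaces $\mathfrak g_\alpha t^j$. Then
$$\xi_f=\sum_{y_b\in\mathfrak s}z^b(f)\,\bar y_b .\tag{3.1}$$
The $z^b$ in this sum form a basis of $\mathfrak j$, hence an invariant frame on the group $W_\mu$. Write the invariant one-form dual to $z^b$ as a finite sum $\sum a_i\,df_i$. Then (3.1) gives $\bar y_b=\sum a_i\xi_{f_i}$. So the $\bar y$ and the $\xi_f$ generate the same $\mathcal O(W)$-module.

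Finally, $\mathfrak u$ spans the directions along $U$, and the $W$-component of $y$ at $(u,w)$ is $\overline{\operatorname{Ad}_{u^{-1}}y}$. The lemma follows. ∎

For $y\in\mathfrak t$, let $p_y$ be the function on the group $W_\mu$ that pairs $y$ with the coefficient of $t^{-1}$. By (3.1), $\xi_{p_y}=\bar y$. Thus the $T$-action is Hamiltonian.

Let $s$ be the extremal section of $\mathcal L$ that is nonzero at $t^\mu$. It trivializes $\mathcal L$ on the chart, and it is a $\mathfrak g$-highest vector of weight $\iota\mu$. Restriction to the chart gives an injection
$$E^m:=\Gamma(\mathrm{Gr},\mathcal I_\mu\otimes\mathcal L^m)\hookrightarrow \mathcal O(U)\,du\otimes\mathcal O(W_\mu)^*\otimes s^m.\tag{3.2}$$
Here $du$ is an invariant volume form and $*$ denotes the graded dual.

Grade $E^m$ by loop rotation, so that $\mathfrak g t^{-j}$ raises degree by $j$. Normalize the grading so that $du\otimes\mathrm{ev}\otimes s^m$ has degree $0$, where $\mathrm{ev}$ is evaluation at the vertex. Functionals on $\mathcal O(W_\mu)_d$ have degree $d$, and a coordinate on $U$ dual to $\mathfrak g_\alpha t^j$ has degree $j$. So **$E^m$ is nonnegatively graded**.

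Put $\mathcal T_\mu=(E^h)^K$, and let $\mathcal T^\lambda_\mu\subset\mathcal T_\mu$ be the subspace killed by the ideal of $X_\lambda$. Then $\mathcal T_\mu=\bigcup_\lambda\mathcal T^\lambda_\mu$. The isomorphism (2.1) for $O_\mu$ gives an element $\sigma=du\otimes\mathrm{ev}\otimes s^h\in\mathcal T_\mu$ of degree $0$.

**Proposition 3.2.** *In every type, $\mathcal T^\lambda_\mu\cong HP_0(W^\lambda_\mu)^*$ as graded spaces, and*
$$M(W^\lambda_\mu)\cong\bigoplus_{\mu\le\nu\le\lambda}IC(W^\nu_\mu)\otimes HP_0(W^\lambda_\nu),\tag{3.3}$$
*where $\nu$ runs over dominant coweights.*

*Proof.* Put $X=X_\lambda$. By (2.1) and normality, $\omega_X=\mathcal L^{-h}|_X$. Derivations act on it on the right by $\eta\cdot v=-\operatorname{Lie}_v\eta$.

Embed $X$ equivariantly in a projective space $\mathbb P$. Let $M_\lambda$ be the quotient of $\omega_X\otimes_{\mathcal O_{\mathbb P}}D_{\mathbb P}$ by the submodule generated by
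$$(\eta\cdot y)\otimes1-\eta\otimes y\qquad(\eta\in\omega_X,\ y\in\mathfrak k).$$
These relations say that the derivative of the $K$-action agrees with the action through vector fields. So $M_\lambda$ is a coherent $K$-equivariant D-module. By construction,
$$\operatorname{Hom}(M_\lambda,\mathcal F)=\operatorname{Hom}_{\mathcal O}(\omega_X,\mathcal F_X)^{\mathfrak k}.$$
In particular $\operatorname{Hom}(M_\lambda,\mathcal I_\nu)=\mathcal T^\lambda_\nu$. Semisimplicity gives
$$M_\lambda\cong\bigoplus_{\nu\le\lambda}\mathcal I_\nu\otimes(\mathcal T^\lambda_\nu)^*.\tag{3.4}$$

Let $\Omega$ be the Liouville form on the open leaf of $W$. By normality, $du\wedge\Omega$ generates $\omega_X$ on the whole chart. Units on $U\times W$ are constant, so we may assume $du\wedge\Omega=s^{-h}$.

An $\mathcal O$-linear map $\phi:\omega_X\to\mathcal F_X$ that commutes with a derivation $v$ also commutes with $av$, for any function $a$. Indeed, $n\cdot(av)=(na)\cdot v$ in both modules. By Lemma 3.1, $\phi$ is therefore $\mathfrak k$-equivariant on the chart exactly when it commutes with $\mathfrak u$ and all $\xi_f$. These fields kill $du\wedge\Omega$, so the condition is that they kill $\phi(du\wedge\Omega)$. Hence
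$$M_\lambda|_{U\times W}\cong\omega_U\boxtimes M(W).$$

For $\nu\ge\mu$, the module $\mathcal I_\nu$ restricts to $\omega_U\boxtimes IC(W^\nu_\mu)$. These restrictions are simple and pairwise non-isomorphic. The other $\mathcal I_\nu$ restrict to zero. By (3.4), restriction therefore identifies $\mathcal T^\lambda_\mu$ with $\operatorname{Hom}(M(W),\delta_{t^\mu})$.

The latter space consists of the $\tau\in\mathcal O(W)^*$ that vanish on brackets. The section corresponding to $\tau$ is $du\otimes\tau\otimes s^h$, so degrees are preserved. This proves the first claim. Applying it to each $\nu$ and restricting (3.4) gives (3.3). ∎

## 4. Lowering the level by one

Put $E=E^{h+1}$, a module of level $-h-1$. Its Sugawara operator is
$$S_0=-\tfrac12\Big(C+2\sum_{j>0}\sum_a(x^at^{-j})(x_at^j)\Big).$$
Here $x_a,x^a$ are dual bases of $\mathfrak g$. The Casimir element $C$ acts on $V_\nu$ by $C(\nu)=(\nu,\nu+2\rho)$. We have $[S_0,xt^{-j}]=j\,xt^{-j}$.

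**Lemma 4.1.** *The operator $S_0-\deg$ is a scalar on $E$.*

*Proof.* Let $\mathbf d$ be the loop rotation vector field, lifted to the line bundle. It acts on $E$ as $\deg$ plus a constant. The operator $Z=S_0-\mathbf d$ commutes with $\widehat{\mathfrak g}\rtimes\mathbb C\mathbf d$ on any smooth module of this level.

By the definition of direct image, the right side of (3.2) is $\omega(U)\otimes_{D(U)}\mathcal B$. Here $\mathcal B\cong D(U)\otimes\mathcal O(W_\mu)^*$ is the transfer bimodule. It consists of the continuous differential operators from $\mathcal L^{-h-1}$ to functions on $Ut^\mu$. It is free over $\mathcal O(U)$, and the action of $D(U)$ commutes with the smooth action of $\widehat{\mathfrak g}\rtimes\mathbb C\mathbf d$. It suffices to show that $Z$ is a scalar on $\mathcal B$.

Let $\mathfrak m\subset\mathcal O(U)$ be the ideal of the identity. The fibre $\mathcal B/\mathfrak m\mathcal B$ is the module of distributions at $t^\mu$. It is freely generated by the delta function over the enveloping algebra of $\mathfrak u\oplus\mathfrak j$.

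All summands of $\mathfrak u\oplus\mathfrak j$ satisfy $j-\langle\alpha,\mu\rangle<0$. So the $(\mathfrak t\oplus\mathbb C\mathbf d)$-weight of the generator has multiplicity one. Hence $Z$ acts on this fibre by a scalar $c$.

Thus $(Z-c)\mathcal B$ is a $D(U)$-submodule of $\mathfrak m\mathcal B$. Differentiating shows that it lies in $\bigcap_k\mathfrak m^k\mathcal B=0$. ∎

**Lemma 4.2.** *The space $E^{t\mathfrak k}$ equals the degree-zero part $E_0$, and $E_0\cong V_{\iota\mu}$.*

*Proof.* The grading is nonnegative, so $E_0\subset E^{t\mathfrak k}$. The product $\sigma s\in E_0$ is a highest vector of weight $\iota\mu$. By (3.2), it spans $E_0[\iota\mu]$.

Suppose that $V_\nu\subset E^{t\mathfrak k}$ lies in degree $n$. Comparing $S_0-\deg$ on $V_\nu$ and on $\sigma s$ gives
$$C(\iota\mu)-C(\nu)=2n\ge0.\tag{4.1}$$

We claim that $\iota\mu$ is a weight of $V_\nu$. Away from the boundary of $O_\mu$, filter $\mathcal I_\mu\otimes\mathcal L^{h+1}$ by the order of normal derivatives along $O_\mu$. By (2.1), the graded pieces are $\operatorname{Sym}^i\mathcal N\otimes\mathcal L$, where $\mathcal N$ is the normal bundle. Its fibre
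$$\mathcal N_{t^\mu}=\mathfrak g((t))/(\mathfrak k+\operatorname{Ad}_{t^\mu}\mathfrak k)$$
is the continuous dual of $\mathfrak s$.

Take the leading symbol of the inclusion of $V_\nu$ and evaluate it at $t^\mu$. For large $M$, this gives a nonzero $K_\mu$-equivariant polynomial map
$$F:\mathfrak s/t^M\mathfrak k\longrightarrow\operatorname{Hom}(V_\nu,\mathbb C_{\iota\mu}).$$
The $K_\mu$-conjugates of $\mathfrak t[t]/t^M$ are dense in the source, because the action map has surjective differential at a regular element of $\mathfrak t$. So $F(y)\ne0$ for some $y\in\mathfrak t[t]/t^M$. Since $T$ fixes $y$, the map $F(y)$ is $T$-equivariant. This proves the claim.

As $\iota\mu$ is a dominant weight of $V_\nu$, we have $C(\nu)\ge C(\iota\mu)$, with equality only if $\nu=\iota\mu$. Now (4.1) forces $\nu=\iota\mu$ and $n=0$. The multiplicity is one because $\dim E_0[\iota\mu]=1$. ∎

For $\tau\in\mathcal T^{\lambda'}_\mu$, multiplication by $\tau$ is a $K$-equivariant map $m_\tau:\Gamma(X_{\lambda'},\mathcal L)\to E$. Let $\mathrm{pr}:E\to E_0$ be the projection. The composite $\mathrm{pr}\circ m_\tau$ is an element of $(D_{\lambda'}\otimes V_{\iota\mu})^G$. Letting $\lambda'$ grow, we obtain a linear map
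$$\Psi:\mathcal T_\mu\longrightarrow(L\otimes V_{\iota\mu})^G .$$

Grade $L$ by energy, and let $e$ be the energy of the extremal vector dual to $s$. If $\tau$ has degree $d$, then $m_\tau$ sends sections dual to $L_{e+i}$ into $E_{d-i}$. So $\Psi$ takes degree $d$ to energy $e+d$.

**Proposition 4.3.** *In every type, $\Psi$ is injective, and $\mathcal T^\lambda_\mu=\Psi^{-1}\big((D_\lambda\otimes V_{\iota\mu})^G\big)$.*

*Proof.* Let $\tau\in\mathcal T^{\lambda'}_\mu$ with $\lambda'\ge\lambda$. Let $I\subset\Gamma(X_{\lambda'},\mathcal L)$ be a $K$-submodule with $\mathrm{pr}(m_\tau(I))=0$. Then $m_\tau(I)$ is a finite-dimensional $K$-submodule contained in $E_{>0}$. If it were nonzero, it would contain a nonzero $t\mathfrak k$-invariant vector, contrary to Lemma 4.2. Therefore $m_\tau(I)=0$.

Take $I$ to be the whole space. Since $\mathcal L$ is globally generated, $\Psi(\tau)=0$ implies $\tau=0$.

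Next take $I$ to be the space of sections vanishing on $X_\lambda$. If $\Psi(\tau)\in D_\lambda\otimes V_{\iota\mu}$, these sections kill $\tau$. They cut out $X_\lambda$ as a scheme, so $\tau\in\mathcal T^\lambda_\mu$. The converse holds by construction. ∎

## 5. Proof of Theorem A

Let $\mathfrak g$ be simply laced, with root lattice $Q$. Put $\varphi=\prod_{n\ge1}(1-q^n)$. We compare the Hilbert series of the source and target of $\Psi$.

The number of positive roots of height $n$ equals the number of exponents that are at least $n$. Hence $\mathfrak z$ has Hilbert series $\varphi^{-r}\prod_{\alpha>0}(1-q^{(\rho,\alpha)})$. The principal grading on $\check V_\mu$, normalized to start in degree $0$, has series
$$\prod_{\alpha>0}\frac{1-q^{(\mu+\rho,\alpha)}}{1-q^{(\rho,\alpha)}}.$$
Theorem 2.1 gives $\mathcal T_\mu\cong\mathcal V_\mu$. The lowest degree of $\mathcal T_\mu$ is $0$, attained by $\sigma$. So $\mathcal T_\mu$ has Hilbert series
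$$\varphi^{-r}\prod_{\alpha>0}\big(1-q^{(\mu+\rho,\alpha)}\big).\tag{5.1}$$

By Frenkel–Kac [FK], we can normalize the energy so that
$$\operatorname{ch}L=\varphi^{-r}\sum_{\beta\in\mu+Q}e^{-\beta}q^{(\beta,\beta)/2}.$$
The extremal vector dual to $s$ then has energy $(\mu,\mu)/2$. By the Weyl character formula, $(L\otimes V_\mu)^G$ has series
$$\varphi^{-r}\sum_w\operatorname{sgn}(w)\,q^{|\mu+\rho-w\rho|^2/2}
=q^{(\mu,\mu)/2}\,\varphi^{-r}\sum_w\operatorname{sgn}(w)\,q^{(\mu+\rho,\,\rho-w\rho)}.$$
By the Weyl denominator formula, this is $q^{(\mu,\mu)/2}$ times (5.1). So the injection $\Psi$ is bijective. Propositions 3.2 and 4.3 now give
$$HP_0(W^\lambda_\mu)_d^{\,*}\cong\big((D_\lambda)_{(\mu,\mu)/2+d}\otimes V_\mu\big)^G .$$

By [FL], $D_\lambda\cong\Delta(-w_0\lambda)$, with degree $k$ corresponding to energy $(\lambda,\lambda)/2-k$. Applying the diagram automorphism $-w_0$ gives the first equality of Theorem A.

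The second equality is known [KN, N1]; we recall the derivation. Let $\mathfrak M(\lambda,\mu)$ be the smooth quiver variety, of dimension $2n_{\lambda\mu}$. It has no odd cohomology. Kodera and Naoi [KN] prove that
$$\dim\Delta(\lambda)_k[\mu]=\dim H^{2(n_{\lambda\mu}-k)}(\mathfrak M(\lambda,\mu)).\tag{5.2}$$
By the decomposition theorem for quiver varieties [N1, §15], the right side equals
$$\sum_\nu\dim IH^{2(n_{\lambda\nu}-k)}(\mathfrak M_0(\lambda,\nu))\cdot\dim V_\nu[\mu].$$
The left side equals $\sum_\nu[\Delta(\lambda)_k:V_\nu]\dim V_\nu[\mu]$. The matrix of dominant weight multiplicities is unitriangular, so the coefficients agree. ∎

## 6. Proof of Theorem B

Now let $\mathfrak g$ be arbitrary. Let $\ell_\lambda(\mu)$ be the length at $t^\mu$ of the fixed-point scheme $X_\lambda^T$. It is Weyl invariant in $\mu$. For dominant $\mu$, the chart shows that it equals $\dim\mathcal O(W^T)$, where $W=W^\lambda_\mu$.

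**Lemma 6.1.** $\displaystyle\sum_{\mu\le\nu\le\lambda}\dim HP_0(W^\lambda_\nu)\cdot\dim\check V_\nu[\mu]\le\ell_\lambda(\mu).$

*Proof.* Choose $y\in\mathfrak t$ on which no nonzero weight vanishes. Embed $W$ in a vector space $A$, with vertex at $0$, so that $p_y$ is the restriction of a linear function $p_0\in A^*$.

Evens and Mirković [EM] prove that the conormal bundle of $O_\mu$ has multiplicity $\dim\check V_\nu[\mu]$ in the characteristic cycle of $\mathcal I_\nu$. By (3.3), the left side of the lemma is therefore the multiplicity of $T_0^*A=0\times A^*$ in the characteristic cycle of $M(W)$.

For the order filtration, $\operatorname{gr}M(W)$ is a quotient of $\mathcal O(Y)$. Here $Y\subset W\times A^*$ is the subscheme defined by the symbols $(x,p)\mapsto\{f,p\}(x)$.

The fibre of $Y$ over $p_0$ is the zero scheme of the vector field $y$, which is $W^T$. By Nakayama's lemma, $\widehat{\mathcal O}_{Y,(0,p_0)}$ is generated by $\ell_\lambda(\mu)$ elements over $\widehat{\mathcal O}_{A^*,p_0}$. So its generic rank is at most $\ell_\lambda(\mu)$. This bounds the multiplicity of $Y$ along $0\times A^*$. ∎

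Write $\lambda=\sum_k\lambda_k$ as a sum of fundamental coweights, and put $\check V=\bigotimes_k\check V_{\lambda_k}$. Assume that $W$ has a symplectic resolution. Then [KWWY, Thm. 2.9] gives two facts.

1. The convolution morphism for $(\lambda_k)$ restricts to a conical symplectic resolution $\pi_0$ of $W$.
2. Whenever $\mu=\sum\nu_k$ with $\nu_k$ a weight of $\check V_{\lambda_k}$, every $\nu_k$ is extremal.

By geometric Satake, $\pi_{0*}\omega=\bigoplus_\nu IC(W^\nu_\mu)^{\oplus[\check V:\check V_\nu]}$. For any conical projective symplectic resolution, the direct image of $\omega$ is a quotient of $M(W)$ [PS, §2 and Cor. 3.6]. Hence $[\check V:\check V_\nu]\le\dim HP_0(W^\lambda_\nu)$ for $\mu\le\nu\le\lambda$. With Lemma 6.1 this gives
$$\dim\check V[\mu]=\sum_\nu[\check V:\check V_\nu]\dim\check V_\nu[\mu]\le\sum_\nu\dim HP_0(W^\lambda_\nu)\dim\check V_\nu[\mu]\le\ell_\lambda(\mu).\tag{6.1}$$

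**Proposition 6.2.** *If $W^\lambda_\mu$ has a symplectic resolution, then $\ell_\lambda(\mu)\le\dim\check V[\mu]$.*

This implies Theorem B. Indeed, it forces equality throughout (6.1). Since $\check V_\nu[\mu]\neq0$ for all dominant $\nu\ge\mu$, formula (3.3) then gives $M(W)\cong\pi_{0*}\omega$.

Any other projective symplectic resolution $\pi$ is conical and has the same Betti numbers ([Nam]; see [PS, Rem. 4.5]). So $\pi_*\omega$ is a direct summand of the semisimple module $M(W)$, and its complement has zero total cohomology. Every $IC(W^\nu_\mu)$ has nonzero cohomology, so the complement vanishes.

### Proof of Proposition 6.2

Put $\beta=\lambda-\mu$. Fact 2 implies the following condition:

$(*)$ *There is no $k$ and no dominant $\nu<\lambda_k$ with $\lambda_k-\nu\le\beta$.*

Otherwise $\mu$ would be a weight of $\check V_\nu\otimes\bigotimes_{j\ne k}\check V_{\lambda_j}$, and all weights of $\check V_\nu$ are non-extremal weights of $\check V_{\lambda_k}$. We deduce the inequality from $(*)$.

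**Step 1: simply-laced types.** Hikita's conjecture for slices is proved in [KTWWY, §8]. Together with (5.2), it gives
$$\ell_\lambda(\mu)\le\dim H^*(\mathfrak M(\lambda,\mu))=\dim\Delta(\lambda)[\mu].$$
As a $\mathfrak g$-module, $\Delta(\lambda)\cong\bigotimes_k\Delta(\lambda_k)$ [FL]. Each $\Delta(\lambda_k)$ is the sum of $V_{\lambda_k}$ and modules $V_\nu$ with $\nu<\lambda_k$. By $(*)$, the latter contribute nothing in weight $\mu$. This proves the inequality.

**Step 2: reduction to two families.** Consider the Levi subgroup attached to the support of $\beta$. Its slice embeds in $W$, and both are irreducible varieties of dimension $\langle2\rho,\beta\rangle$. So they coincide.

Thus $W$ is $T$-equivariantly a product of slices, one for each connected component of the support. The space $\check V[\mu]$ factors in the same way, and each factor inherits $(*)$.

We may therefore assume that $\check{\mathfrak g}$ is simple and not simply laced, and that $\beta$ has full support. In Bourbaki's notation for $\check{\mathfrak g}$, write $\lambda=\sum w_i\omega_i$ and $\beta=\sum m_i\alpha_i$, with all $m_i\ge1$. Put $\omega_0=0$.

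* **$B_r$, $r\ge2$.** For $i<r$ we have $\omega_i-\omega_{i-1}=\alpha_i+\dots+\alpha_r\le\beta$. So $\lambda=N\omega_r$.

* **$C_r$, $r\ge3$.** Let $i$ be maximal with $w_i>0$. The coordinates of $\beta$ after the $i$-th are nonpositive, so $m_j\ge2m_r\ge2$ for $i\le j<r$. If $i\ge2$, then
$$\omega_i-\omega_{i-2}=\alpha_{i-1}+2(\alpha_i+\dots+\alpha_{r-1})+\alpha_r\le\beta.$$
So $\lambda=N\omega_1$.

* **$G_2$.** Since $\omega_2-\omega_1=\alpha_1+\alpha_2$, we have $w_2=0$. Dominance of $\mu$ gives $m_1\ge2m_2$, so $\omega_1=2\alpha_1+\alpha_2\le\beta$. Thus $\lambda=0$, which is impossible.

* **$F_4$.** The identities $\omega_1-\omega_4=\alpha_1+\alpha_2+\alpha_3$ and $\omega_2-\omega_1-\omega_4=\alpha_2+\alpha_3$ give $w_1=w_2=0$. Dominance gives $m_2\ge2m_1$ and $m_3\ge2m_2-m_1\ge3$. Then $\omega_3-\omega_1=\alpha_2+2\alpha_3+\alpha_4$ gives $w_3=0$. Dominance now gives $m_4\ge2(m_3-m_2)\ge2$. So $\omega_4=\alpha_1+2\alpha_2+3\alpha_3+2\alpha_4\le\beta$, and again $\lambda=0$.

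**Step 3: $\mathfrak g=\mathfrak{sp}_{2r}$ and $\lambda=\frac N2(1,\dots,1)$.** The variety $X_\lambda$ embeds in the scheme of lattices $\Lambda\subset\mathbb C[[t]]^{2r}$ with symplectic dual $t^{-N}\Lambda$.

A $T$-fixed family of such lattices is a sum of rank-one lattices. Near $t^\mu$, it is given by $r$ factorizations $a_ib_i=t^N$ into monic polynomials, with $\deg a_i=N/2+\mu_i$. The coordinate ring of each factorization scheme is the cohomology ring of a Grassmannian. Hence
$$\ell_\lambda(\mu)\le\prod_i\binom N{N/2+\mu_i}.$$
This is the multiplicity of $\mu$ in the $N$-th tensor power of the spin representation, as required.

**Step 4: $\mathfrak g=\mathfrak{so}_{2r+1}$ and $\lambda=N\epsilon_1$, with $N$ even.** Write the orthogonal space as $H=H'\oplus\mathbb C$, with $\dim H'=2r$, and use orthonormal bases. Let $X_N(H)$ and $X_N(H')$ be the Schubert varieties for $N\epsilon_1$. We claim that
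$$X_N(H)\cap\mathrm{Gr}_{SO(H')}=X_N(H')\quad\text{as schemes.}\tag{6.2}$$

Consider pairs $(g,P)$ with $g\in SO(H)_1[[t^{-1}]]$ and $P$ a monic polynomial of degree $N$. Let $\mathcal W^\circ(H)$ be the set of pairs such that $P$ has distinct roots, $Pg$ is polynomial, and $g$ has a residue of rank one at every root.

Its reduced closure $\mathcal W(H)$ is the big cell of the symmetrized Beilinson–Drinfeld Schubert variety for $(\epsilon_1,\dots,\epsilon_1)$. It is irreducible. Its scheme-theoretic fibre over $P=t^N$ is the reduced slice $W_0^{N\epsilon_1}$ ([Zh, §1.2], [DFF]). The same statements hold for $H'$.

Write $g$ in block form and define a morphism on $\mathcal W(H)$ by
$$R\left(\begin{pmatrix}a&b\\c&d\end{pmatrix},P\right)=(g',P')=\Big(a-\frac{bc}{1+d},\ \frac{1+d}2\,P\Big).$$
The relations $a^{\top}a+c^{\top}c=1$, $a^{\top}b=-d\,c^{\top}$ and $b^{\top}b=1-d^2$ show that $g'$ is orthogonal. Also, $P'$ is a monic polynomial of degree $N$. On the subscheme $\{b=c=0,\ d=1\}$, the map $R$ is the identity.

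We show that $R$ maps a general point into $\mathcal W^\circ(H')$. For such a point, $P'$ has distinct roots, because this open condition holds on $\mathcal W^\circ(H')$. Moreover $P'$ is prime to $P$, because after a general constant conjugation $d$ has a pole at each root of $P$.

The $2\times2$ minors of $g$ have at most simple poles, since its residues have rank one. So $P'g'=\frac12P(a+ad-bc)$ is polynomial.

At a root of $P'$, the matrix $g$ is regular and $1+d$ has a simple zero. Then $b^{\top}b=cc^{\top}=1-d^2$ has a simple zero, so neither $b$ nor $c$ vanishes there. Thus the residue of $g'$ has rank one.

It follows that $R$ maps the reduced scheme $\mathcal W(H)$ into $\mathcal W(H')$. Hence the subscheme $\{b=c=0,\ d=1\}$ of $\mathcal W(H)$ equals $\mathcal W(H')$. Taking fibres over $t^N$ proves (6.2) near $t^0$.

Both sides of (6.2) are stable under $SO(H')[[t]]$ and lie in the neutral component. Every orbit closure in that component contains $t^0$. So (6.2) holds everywhere.

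The $T$-fixed subscheme of the affine Grassmannian is the affine Grassmannian of the maximal torus [Zh, §1.3]. It therefore lies in $\mathrm{Gr}_{SO(H')}$, and (6.2) gives $X_N(H)^T=X_N(H')^T$. In type $D_r$ the coweight $\epsilon_1$ is minuscule, so $(*)$ holds. Step 1 now yields
$$\ell_{N\epsilon_1}(\mu)\le\dim(\mathbb C^{2r})^{\otimes N}[\mu]\quad\text{for all }\mu.$$
This is the required bound, since the vector representations of $\mathfrak{so}_{2r}$ and $\mathfrak{sp}_{2r}$ have the same weights.

**Step 5: the same family with $N$ odd.** Let $\ell_N$ be the total length of $X_N(H)^T$, so that $\ell_1=2r$. There is a $T$-equivariant projective degeneration of $X_N(H)\times X_1(H)$ to $X_{N+1}(H)$ [Zh, §1.2]. Its fixed-point scheme is finite over the base. Semicontinuity and Step 4 give
$$2r\,\ell_N\le\ell_{N+1}\le(2r)^{N+1}.$$

On the other hand, $\epsilon_1$ is minuscule, so every slice $W^{N\epsilon_1}_\mu$ has a symplectic resolution. By (6.1) and Weyl symmetry, $\ell_{N\epsilon_1}(\mu)\ge\dim(\mathbb C^{2r})^{\otimes N}[\mu]$ for every $\mu$. These lower bounds sum to $(2r)^N$, so each is an equality.

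This proves Proposition 6.2, and with it Theorem B. ∎
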